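\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[headings]{fullpage}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\RG}{R\Gamma}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

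\title{$\varepsilon$-isomorphisms, congruences and the $2$-parity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $2$-parity conjecture for two classes of abelian varieties of arbitrary dimension, polarization and reduction type: those over a totally real field whose $2$-division field is totally real or CM, and those over any number field whose mod $2$ Galois image has a normal Sylow $2$-subgroup. Both cases rest on a congruence theorem: for a symplectic geometric $2$-adic representation whose local factors have no central pole, the validity of the conjecture depends only on the semisimplified mod $2$ representation. The proof combines $2$-adic $\varepsilon$-isomorphisms in families with the logarithm on $K_1$ of group rings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The local $\varepsilon$-factors of a symplectic Galois representation are signs, and their product is expected to give the parity of a Selmer rank. Selmer groups are computed by descent, so this expectation forces root numbers to respect congruences. The $\varepsilon$-isomorphisms conjectured by Kato \cite{Kato} and Fukaya--Kato \cite{FK} are the natural mechanism, and their behaviour under congruences was one motivation for the work of Bellovin and Venjakob \cite{BV}. At the prime $2$ there is a further difficulty: a congruence does not determine a sign.

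Let $K$ be a number field and $V$ a geometric $2$-adic representation of $G_K$ with a perfect alternating pairing into $\Q_2(1)$. Let $w(V)$ be its global root number. We assume:
\begin{itemize}
\item[(H)] at no finite place does the Weil--Deligne representation of $V$ contain the trivial representation.
\end{itemize}
The \emph{$2$-parity conjecture} asserts that
\[\fd(V):=(-1)^{\dim H^1_f(K,V)}\,w(V)\]
equals $1$. The Tate module of an abelian variety $A$ satisfies (H), and the conjecture then says that the root number of $A$ gives the parity of the corank of its $2^\infty$-Selmer group. The aim of this article is to prove the following.

\begin{theorem}\label{thm:A}
Let $A$ be an abelian variety over a number field $K$. The $2$-parity conjecture holds for $A/K$ in each of the following cases:
\begin{enumerate}
\item $K$ is totally real and $K(A[2])$ is totally real or CM;
\item $\Gal(K(A[2])/K)$ has a normal Sylow $2$-subgroup.
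\end{enumerate}
\end{theorem}

Nothing is assumed about the polarization or about the reduction at any prime. Case (1) covers the Jacobians of all curves $y^2=P(x)$ over $\Q$ for which $P$ has only real roots. These form a positive proportion of the hyperelliptic curves of each genus, and most of them have full symmetric Galois group. Case (2) covers all abelian varieties with rational $2$-torsion. If the $2$-primary part of the Tate--Shafarevich group is finite, one obtains the parity of the Mordell--Weil rank. Theorem \ref{thm:general} is the version for Galois representations. It is deduced from the next result, in which $\overline V$ is the semisimplified reduction of $V$.

\begin{theorem}\label{thm:B}
Let $V$ and $V'$ be symplectic geometric $2$-adic representations of $G_K$ satisfying \textup{(H)}. If $\overline V\cong\overline{V'}$, then $\fd(V)=\fd(V')$.
\end{theorem}

The Hodge--Tate weights may differ, the coefficient field may be ramified, and the congruence need not respect the pairings.

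For elliptic curves the $2$-parity conjecture is known over $\Q$ \cite{Monsky}, in the presence of a $2$-isogeny and over quadratic extensions of the field of definition \cite{KT,DD}, and over totally real fields \cite{DD,GM}. Green and Maistret \cite{GM} proved Theorem \ref{thm:B} for elliptic curves with isomorphic $2$-torsion. In higher dimension, Morgan \cite{Morgan} treats hyperelliptic Jacobians over quadratic extensions, and \cite{DM,G2} treat semistable abelian surfaces. These works use explicit equations and local hypotheses. For odd $p$, the study of parity under congruences goes back to Mazur--Rubin \cite{MR} and Nekov\'a\v r \cite{NekComp}, and an analogue of case (2) for isogenies is in \cite{CFKS}. The idea of controlling the sign at $p$ by Kato's $\varepsilon$-isomorphism is due to Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}, who carry it out in rank two.

The key ingredient is a multiplicative function $f$ on all $2$-adic representations of $G_\Q$, not necessarily self-dual. It compares Poitou--Tate duality with local $\varepsilon$-isomorphisms, satisfies $f(Y)f(Y^*)=C^{\rk Y}$, and recovers $\fd$ on symplectic representations. Apart from its factor at $2$, it comes from $K_1$ of a group ring. We solve the functional equation in $K_1$ by means of the logarithm of Oliver and Taylor, as is done in computations of surgery groups. The obstruction is carried by elements conjugate to their inverses, and a pro-$2$ Galois group has very few of these.

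The $\varepsilon$-isomorphisms at $2$ are built from the bases of $D^{\psi=0}$ used in \cite{Colmez,KPX}, in the spirit of Nakamura's conjectural definition \cite{Nak2}. We compare them with root numbers only for symplectic modules. That comparison uses a global-to-local argument over totally real fields, as in \cite{DD}.

We do not prove the $2$-parity conjecture in general. The argument of \S\ref{sec:app} reduces it to dihedral mod $2$ representations of arbitrary number fields, and we settle only the totally real ones.

Section \ref{sec:eps} constructs the local isomorphisms and \S\ref{sec:coh} the function $f$. Section \ref{sec:cong} shows that $f$ respects congruences, and \S\ref{sec:dR} identifies it with $\fd$. Theorem \ref{thm:A} is proved in \S\ref{sec:app}. Two appendices contain algebraic lemmas.

\section*{Notation and Conventions}

Coefficients lie in a finite extension $E/\Q_2$ with integers $\cO$, enlarged as needed. Put $W=W(\overline\F_2)$. The letter $R$ denotes a complete local noetherian $\Z_2$-algebra with finite residue field $k$, and $\widetilde R=R\widehat\otimes_{W(k)}W$. Global representations are finitely ramified, and $\Ind$ without indices is induction to $G_\Q$ or $G_{\Q_2}$.

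The cyclotomic character $\chi$ has Hodge--Tate weight $1$. Write $\chi=\omega\langle\chi\rangle$ with $\omega$ quadratic and $\langle\chi\rangle\equiv1\bmod4$, and fix a character $\lambda\equiv1\bmod 2$ with values in $W(\F_4)$ and $\lambda^2=\langle\chi\rangle$. Put $T^*=T^\vee(1)$. \emph{Symplectic} refers to a perfect alternating pairing into $R(1)$. For a quadratic extension $M/M_0$ we write $\eta_{M/M_0}$ for its character, $\Ver$ for the transfer and $t$ for an element of $G_{M_0}\smallsetminus G_M$.

For a symplectic representation of $G_\Q$, the local root numbers $w_\ell=\pm1$ are those of its Weil--Deligne representations \cite{Deligne}. If it is de Rham, $w_\infty=(-1)^h$, where $h$ is the sum of the positive Hodge--Tate weights. Over $K$ we have $w(V)=w(\Ind V)$, so $\fd(V)=\fd(\Ind V)$.

For a profinite group $G$ put $K(G)=\varprojlim K_1(W[\Delta])$, over the finite quotients $\Delta$. An element $x\in K(G)$ has a determinant $x(T)\in\widetilde R^\times$ on each representation $T$ over $R$. Since $SK_1(W[\Delta])=0$ \cite{IV}, it is determined by its values on Artin representations.

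Let $L$ be a Lagrangian in a space $H$ of dimension $2n$ with a perfect symmetric or alternating form. Put $\bv_L=x_1\wedge y_1\wedge\dots\wedge x_n\wedge y_n\in\det H$, where $(x_i)$ is a basis of $L$ and $\langle x_i,y_j\rangle=\delta_{ij}$. In the alternating case this is independent of $L$ and is denoted $\Pf$. In the symmetric case
\begin{equation}\label{eq:lag}
\bv_{L'}=(-1)^{n-\dim(L\cap L')}\bv_L .
\end{equation}

\section{$\varepsilon$-isomorphisms for families of $(\varphi,\Gamma)$-modules}\label{sec:eps}

We use the cohomology theory of \cite{KPX}. Let $A$ be a reduced affinoid algebra and $D$ a $(\varphi,\Gamma)$-module of rank $d$ over the Robba ring of $\Q_2$ with coefficients in $A$. Then $\det D$ is generated by an invertible $A$-module $L(D)$ on which $\varphi$ and $\Gamma$ act through a character $\delta_D$ of $\Q_2^\times$. A module over a field is \emph{generic} if $H^0(D)=H^2(D)=0$.

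\begin{theorem}\label{thm:eps}
There are isomorphisms $\varepsilon(D):L(D)\to\Det\RG(D)^{-1}$ with the following properties.
\begin{enumerate}
\item They are compatible with isomorphisms, base change and exact sequences.
\item There is $c_0\in\Q_2^\times$ such that, for $D$ generic and dual bases $e,e^*$ of $L(D),L(D^*)$, Tate duality gives $\langle\varepsilon(D)e,\varepsilon(D^*)e^*\rangle=c_0^d\,\delta_D(-1)$.
\item Let $T$ be the universal framed deformation, over $R$, of a mod $2$ representation of $G_{\Q_2}$. On the generic fibre, $\varepsilon$ is a power of $2$ times a basis of $\widetilde R\otimes_R(\Det T\cdot\Det\RG(\Q_2,T))$.
\end{enumerate}
\end{theorem}

\subsection{Construction of the isomorphism}

Let $\pi$ be the variable of the Robba ring. Choose $r_0<1$ such that $D$, and all elements of $D^{\psi=1}$, are defined for $0<v(\pi)\le r_0$. For an interval $J$ let $B^J$ and $D^J$ be the functions and the sections over $v(\pi)\in J$. Fix $r\le r_0/2$ and put $I=[r/2,r]$.

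For $m\ge2$ let $\gamma_m\in\Gamma$ satisfy $\chi(\gamma_m)=\exp(2^m)=1+2^ma_m$. Then $\gamma_{m+1}=\gamma_m^2$ and
\[\gamma_m\big((1+\pi)\varphi^mx\big)=(1+\pi)\varphi^m\big((1+\pi)g_mx\big),\qquad g_m=(1+\pi)^{a_m-1}\gamma_m .\]
For closed $J$, the operators $g_m$ tend to $1$ in norm on $D^J$. So for large $m$ we may substitute $\pi_m=(1+\pi)g_m-1$ for $\pi$ in any $b\in B^J$. Telescoping $\pi_m^j-\pi^j$ gives
\[\|b(\pi_m)-b\|\le \mathrm{const}\cdot\|b\|\,\|g_m-1\|.\]
Let $D^J_m$ be $D^J$ with this new $B^J$-module structure. If $(e_i,e_i^*)$ is a dual basis of the projective module $D^J$, then $\alpha_m(x)=\sum e_i^*(x)(\pi_m)e_i$ defines $B^J$-linear maps $\alpha_m:D^J\to D^J_m$ which tend to the identity. They are isomorphisms for large $m$. Any two sequences of linear maps tending to the identity differ by automorphisms whose determinants tend to $1$.

Let $\cW$ be the disc of characters $\kappa$ of $\Gamma/\{\pm1\}$, with coordinate $X=\kappa(\gamma_2)-1$. Let $\cW_m$ be the annulus $v(X)\in I/2^{m-2}$. The function $\kappa(\gamma_m)-1$ is a finite map $q_m$ from $\cW_m$ to the annulus $v(\pi)\in I$. The decomposition
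\[(D^{I/2^m})^{\psi=0}=\bigoplus_{a\in(\Z/2^m)^\times}(1+\pi)^a\varphi^m(D^I)\]
shows that this $\Gamma$-module is induced from $D^I_m$. Its $\{\pm1\}$-invariant part is thus the vector bundle $\cM_m=q_m^*D^I_m$ on $\Sp A\times\cW_m$. The bundles $\cM_m$, for $m\ge m_0$, agree on the circles where consecutive annuli meet, because their module structures extend the action of $\Gamma$ by continuity.

The Iwasawa complex $[\psi-1:D\to D]$, in degrees $1$ and $2$, defines a perfect complex $C_\psi$ on $\Sp A\times\cW$ whose fibre at $\kappa$ is $\RG(D(\kappa^{-1}))$ \cite[\S4.4]{KPX}.

\begin{lemma}
For large $m$, the map $1-\varphi$ identifies $C_\psi$ with $\cM_m[-1]$ on $\Sp A\times\cW_m$.
\end{lemma}

\begin{proof}
The $A$-modules $D/(\psi-1)$ and $D^*/(\psi-1)$ are finite \cite[\S3.3]{KPX}, so their supports stay away from the boundary of $\cW$. By duality and the Euler characteristic formula, $C_\psi$ is therefore a vector bundle of rank $d$ in degree $1$ over $\cW_m$ for large $m$. It suffices to prove injectivity on fibres. All estimates below persist under specialization, so we may assume that $A$ is a field and $\kappa\in\cW_m(A)$.

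Put $\partial=\gamma_2-\kappa(\gamma_2)$. Let $x\in D^{\psi=1}$ be fixed by $\pm1$, with $(1-\varphi)x\in\partial\cM_m$. Gluing the bundles $\cM_{m'}$, we get $(1-\varphi)x=\partial y$ with $y\in(D^{(0,s]})^{\psi=0}$ and $s=r/2^{m_0}$. For large $m$ the operator $\partial$ is invertible on $D^{[s,2s]}$ and on $D^{[s,s]}$. Indeed it divides $\gamma_m-\kappa(\gamma_m)$, and $\gamma_m\to1$ on these spaces while $|\kappa(\gamma_m)-1|\ge2^{-r}$.

Put $z=\partial^{-1}x\in D^{[s,2s]}$. Then $z=\varphi z+y$ on the circle $v(\pi)=s$, and this formula extends $z$ step by step to $(0,2s]$. The extension satisfies $\partial z=x$ and $(1-\varphi)z=y$, hence $\psi z=z$. So $x\in\partial D^{\psi=1}$.
\end{proof}

For a local basis $e$ of $L(D)$ we obtain a basis of $\Det C_\psi^{-1}$ on $\Sp A\times\cW_m$:
\[\beta_m(e)=\delta_D(2)^{-m}(1-\varphi)^{-1}q_m^*\big((\det\alpha_m)(e)\big).\]
On the circle $\cW_m\cap\cW_{m+1}$ the ratio $\beta_m/\beta_{m+1}$ tends to $1$. To see this, take $J=\{r\}$ and define $\alpha'_m:D^{J/2}\to D_m^{J/2}$ by
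\[\alpha_m'\big(\varphi y_0+(1+\pi)\varphi y_1\big)=\varphi\alpha_{m+1}y_0+(1+\pi_m)\varphi\alpha_{m+1}y_1 .\]
These maps are linear because $\gamma_{m+1}=\gamma_m^2$, and they tend to the identity. Since $\varphi e=\delta_D(2)e$, using $\alpha_m'$ in place of $\alpha_m$ in the definition of $\beta_m$ gives exactly $\beta_{m+1}$.

We now take constant terms. Let $\mathcal L$ be a line bundle on $\Sp A\times\{|X|\le\rho\}$ and $\beta$ a basis on $|X|=\rho$. Use $\beta$ to glue $\mathcal L$ to the trivial bundle on $|X|\ge\rho$. Locally on $\Sp A$, the resulting bundle on $\mathbf P^1_A$ is some $\cO(j)$. Hence there is a unique factorization $\beta=X^jw\beta_+$, where $\beta_+$ is a basis on the disc and $w$ is a unit on $|X|\geq\rho$ with $w(\infty)=1$. Put $\CT(\beta)=\beta_+(0)$.

This operation is multiplicative and commutes with base change. It does not change when the circle moves in an annulus on which $\beta$ is a basis. By Birkhoff factorization, $|\CT(w')-1|\le|w'-1|$ for a function $w'$ with $|w'-1|<1$. Consequently the limit
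\[\varepsilon(D)e=\lim_{m\to\infty}\CT(\beta_m(e))\in\Det\RG(D)^{-1}\]
exists and is a basis. It is independent of the $\alpha_m$. It is also independent of $r$, as one sees by using an interval containing two given choices of $I$.

\subsection{Properties of the isomorphism}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
For an exact sequence, use a dual basis adapted to a splitting of $B^I$-modules. Then $\alpha_m$ preserves the submodule, and (1) follows.

In rank one we may take $\alpha_m(e)=e$, so that $\beta_m(e)=(1-\varphi)^{-1}((1+\pi)e)$. Up to a universal sign and the action of $-1\in\Gamma$, this is the $\varepsilon$-isomorphism of the cyclotomic deformation constructed by Kato and Nakamura; see \cite[\S4.1]{Nak1} and \cite[\S2.3]{Nak2}. By their theorem it extends to a basis on $\cW$, is integral on families of Galois characters, and is compatible with duality after $\xi$ is replaced by $\xi^{-1}$, where $\xi$ is the chosen basis of $\Z_2(1)$. This replacement multiplies it by $\delta_D(-1)$. So (2) and (3) hold in rank one.

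Both sides of (2) are multiplicative in exact sequences of generic modules, and analytic on the generic locus of a family. Any given finite set of modules becomes generic after a general twist. Hence (2) holds for generic trianguline modules. Crystalline points are Zariski dense in the generic fibre of every framed deformation ring \cite{BIP2}, so (2) holds for all generic twists of \'etale modules. After enlarging $E$ these include all generic modules that are pure of some slope. The slope filtration \cite{Kedlaya} and one more twist give the general case.

For (3), add $(\det T)^{-1}$ to $T$. By the rank one case we may then work over the framed deformation ring with trivial determinant. That ring is a $W(k)$-flat complete intersection whose special fibre is a domain \cite[Theorem 1.5]{BIP1}. The ratio of $\varepsilon$ to an integral basis is a unit on its generic fibre, and Lemma \ref{lem:units} applies.
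\end{proof}

Let $D$ be generic and symplectic of rank $2n$. The Tate pairing on $H^1(D)$ is symmetric. For a Lagrangian $L\subset H^1(D)$ define $o(L)$ by
\[\varepsilon(D)\Pf=c_0^n\,o(L)\,\bv_L .\]
The Gram determinants of $\Pf$ and $\bv_L$ are $1$ and $(-1)^n$, and $\delta_D(-1)=(-1)^n$. So $o(L)=\pm1$ by (2). This sign is multiplicative in orthogonal sums and varies with $L$ as in \eqref{eq:lag}. If $U\subset D$ is a generic saturated Lagrangian submodule, then (1) and (2) give
\begin{equation}\label{eq:met}
o(H^1(U))=\delta_U(-1).
\end{equation}

\section{Galois cohomology}\label{sec:coh}

Let $S\supset\{2,17\}$ be a finite set of primes, and $N_0\supset\Q(i)$ a finite Galois extension of $\Q$ unramified outside $S$. Let $G$ be the Galois group over $\Q$ of the maximal pro-$2$ extension of $N_0$ unramified outside $S$, and put $\Lambda=\Z_2[[G]]$. We always take $(N_0,S)$ so large that the representations under discussion factor through $G$. Let $c$ be a complex conjugation and let $\RG_c(T)$ be the fibre of
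\[\RG(G_{\Q,S},T)\to\RG(\langle c\rangle,T)\oplus\bigoplus_{\ell\in S}\RG(\Q_\ell,T).\]
The complexes $\RG_c(\Lambda)$ and $\RG(\Q_\ell,\Lambda)$ are perfect and compatible with base change \cite[\S1.6]{FK}.

\begin{proposition}\label{prop:PT}
The cone of the cup product map $\RG_c(T)\to\RG_c(T^*)^\vee[-3]$ is an extension of
\[B_\infty(T)=[T\xrightarrow{c-1}T\xrightarrow{c+1}T]\qquad(\text{in degrees }0,1,2)\]
by $\bigoplus_{\ell\in S}\RG(\Q_\ell,T)$. This description is obtained by base change from $\Lambda$.
\end{proposition}

\begin{proof}
Since $\Lambda$ is cohomologically trivial for $\langle c\rangle$, Poitou--Tate duality for $\Lambda$ has no archimedean terms \cite[\S\S5.4, 5.7]{NekSC}. It identifies $\RG(G_{\Q,S},\Lambda)$ with the shifted dual of the cohomology of $\Lambda^*$ with supports at the finite places only. So the cone is an extension of a perfect complex $B$ by $\bigoplus\RG(\Q_\ell,\Lambda)$, and the only cohomology of $B$ is $H^0=\Lambda^c$ and $H^2=((\Lambda^*)^c)^\vee$. These modules are induced from the trivial and the sign character of $\langle c\rangle$. Thus $B$ is classified by an element of
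\[H^3\big(\langle c\rangle,\Z_2[[G/\langle c\rangle]]\otimes\mathrm{sign}\big),\]
which is nonzero because $B$ is perfect. If $\langle c\rangle$ is its own centralizer, this group has order $2$, and so $B\cong B_\infty(\Lambda)$.

Suppose that $g\notin\langle c\rangle$ commutes with $c$. Choose an open subgroup $U\ni c$ not containing $g$. Its fixed field $F$ has two distinct real places with the same complex conjugation in $U$. But $H^2(U,\F_2)=H^2(G_{F,S},\F_2)$ \cite[\S10.4]{NSW} contains a class with different invariants at these two places, namely one lifting the quaternion algebra ramified at one of them and at a place above $2$. This is a contradiction.
\end{proof}

\subsection{The function $f$}

Proposition \ref{prop:PT} gives an isomorphism
\begin{equation}\label{eq:PT}
\Det\RG_c(T^*)\cdot\Det\RG_c(T)^{-1}\cong\Det T\cdot\prod_{\ell\in S}\Det\RG(\Q_\ell,T).
\end{equation}
We trivialize both sides. By Tate's global Euler characteristic formula, $\RG_c(\Lambda)$ has class zero in $K_0(\Lambda)$. Choose a trivialization $z$ of its determinant, and use it for both $T$ and $T^*$.

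For odd $\ell$, the complex $\RG(\Q_\ell,\Lambda)$ is the fibre of $1-\mathrm{Fr}$ on the perfect complex $\RG(I_\ell,\Lambda)$. This gives a trivialization $z_\ell$. Consider Deligne's constant $\varepsilon_0(V)=\varepsilon(V)\det(-\mathrm{Fr}\,|\,V^{I_\ell})$. On Artin representations it is a modified Galois Gauss sum. By \cite[Theorem 3.3]{HW} and Taylor's fixed point theorem \cite[Ch.~8]{Taylor}, it is therefore given by an element of $K(G_{\Q_\ell})$. This element computes $\varepsilon_0(V)$ for every $V$: both functions depend only on the semisimplification, whose constituents are unramified twists of Artin representations, and both are bounded analytic functions of the twist.

Let $V$ be symplectic with $H^0(\Q_\ell,V)=0$. Then $\RG(\Q_\ell,V)$ is acyclic and $H^1(I_\ell,V)$ is dual to $V^{I_\ell}$. So $z_\ell$ differs from the acyclic trivialization by $\det(-\mathrm{Fr}\,|\,V^{I_\ell})^{\pm1}$. We use the trivialization $\varepsilon_0^{\pm1}z_\ell$ which, for such $V$, is $w_\ell(V)$ times the acyclic one.

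At $2$ we use $\varepsilon$, divided by the power of $2$ in Theorem \ref{thm:eps}(3). That power is multiplicative in direct sums. It depends only on $\overline V$, because after enlarging $E$ any $V$ has a lattice with semisimple reduction. Choose also a trivialization $z_2$ of $\Det\Lambda\cdot\Det\RG(\Q_2,\Lambda)$ which is defined over the analogous local Iwasawa algebra, and let $u$ be the ratio of the normalized $\varepsilon$ to $z_2$. The framed deformation rings are flat and reduced \cite{BIP1}, so $u(T)\in\widetilde R^\times$ is defined and multiplicative for representations over any $R$. Theorem \ref{thm:eps}(2) and local duality over the Iwasawa algebra give
\begin{equation}\label{eq:locdual}
u(T)u(T^*)=h(T)\qquad\text{for some }h\in K(G_{\Q_2}).
\end{equation}
Here we used the density of generic points, and the fact that $\det T(-1)$ and constants are values of elements of $K(G_{\Q_2})$.

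Let $f(T)\in\widetilde R^\times$ be the ratio of the two trivializations in \eqref{eq:PT}. It is multiplicative in direct sums, commutes with base change, and has the form
\begin{equation}\label{eq:shape}
f=f'\cdot u,\qquad f'\in K(G).
\end{equation}

Let $V$ be a symplectic representation of $G_\Q$ of dimension $2n$, with $H^0(\Q_\ell,V)=0$ for all $\ell$. Let $L$ be the image of $H^1(G_{\Q,S},V)$ in $H^1(\Q_2,V)$, which is a Lagrangian, and let $a$ be the dimension of the kernel. Put
\[F(V)=(-1)^{n+a}\,o(L)\prod_{\ell\ne2}w_\ell(V).\]
This sign is multiplicative and does not depend on $(N_0,S)$.

\begin{proposition}\label{prop:formula}
There is a constant $C$, depending on the choices above, such that:
\begin{enumerate}
\item $f(V)=C^nF(V)$ for $V$ as above, and $F(V)=1$ if $V=Y\oplus Y^*$;
\item $f(Y)f(Y^*)=C^{\rk Y}$ for every representation $Y$ of $G$ over any $R$.
\end{enumerate}
\end{proposition}

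\begin{proof}
Let $V=Y\oplus Y^*$. The intersection $L\cap H^1(\Q_2,Y)$ is the image of $H^1(G_{\Q,S},Y)$. By the Euler characteristic formula and duality, its dimension is congruent to $\dim Y^{c=-1}+a$ modulo $2$. So \eqref{eq:lag} and \eqref{eq:met} give $o(L)=(-1)^{n+a}\det Y(c)\det Y_2(-1)$, where $Y_\ell$ is the restriction to $G_{\Q_\ell}$. Also $w_\ell(V)=\det Y_\ell(-1)$ for odd $\ell$. By reciprocity, $F(V)=1$.

For general $V$, let $Q$ be the kernel of dimension $a$, and $H=H^1(\Q_2,V)$. There are exact sequences
\[0\to V^{c=1}\to H^1_c\to Q\to0,\qquad 0\to H/L\to H^2_c\to H^2(G_{\Q,S},V)\to0 .\]
Identify $V^*$ with $V$; the trivialization $z$ respects this. The cohomology sequence of Proposition \ref{prop:PT} consists of three parts. The eigenspaces $V^{c=\pm1}$ are paired by the symplectic form and contribute $\Pf$, up to a constant depending on $n$. The spaces $L$ and $H/L$ are paired by Tate duality and contribute $\bv_L$. Finally there are isomorphisms $Q\to H^2(G_{\Q,S},V)^\vee$ in degree $1$ and $H^2(G_{\Q,S},V)\to Q^\vee$ in degree $2$. Both come from the cup product $H^1_c\times H^2_c\to E$, so they are transposes up to sign and their determinants cancel.

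Over a field, the determinant isomorphism of a triangle is computed from its cohomology sequence, up to a sign depending only on the ranks of the maps. Therefore
\[f(V)=C(n,a)F(V),\]
where $C(n,a)$ depends only on $(n,a)$, and changing $a$ changes at most its sign. Moreover $C(n,a)$ is multiplicative under direct sums. It remains to show that $(1,0)$ and $(1,1)$ occur and that $C(1,1)=C(1,0)$. We determine this universal sign from an example.

Let $T$ be the Tate module of $y^2=x^3-4x$ and $\eta$ the character of $\Q(\sqrt{17})$. The twist by $\eta$ is $y^2=x^3-34^2x$. Classical $2$-descent shows that these curves have ranks $0$ and $2$ and that their Tate--Shafarevich groups have no $2$-torsion. So $a=0$ and $a=1$ respectively. The curves are isomorphic over $\Q_2$ and have the same $w_\ell$ for odd $\ell$. In both cases $a+\dim(L\cap H^1_f)$ is even, so $F$ takes the same value on them by \eqref{eq:lag}.

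Let $\eta$ identify a quotient of $G$ with $C_2$. The unit $f(T\otimes\Z_2[C_2])/f(T)$ of $W[C_2]$ has values $1$ and $C(1,1)/C(1,0)=\pm1$, so it is a group element. Now $T$ is congruent modulo $2$ to $T_0=\langle\chi\rangle^s\oplus(\langle\chi\rangle^s)^*$. For general $s\in\Z_2$, both $T_0$ and $T_0\otimes\eta$ have $a=0$, by the weak Leopoldt theorem for the cyclotomic $\Z_2$-extension. So the corresponding unit for $T_0$ is $1$. The two units agree modulo $2$, hence are equal. This proves (1).

By \eqref{eq:locdual} and \eqref{eq:shape}, $Y\mapsto f(Y)f(Y^*)$ is given by an element of $K(G)$. By (1) it equals $C^{\rk Y}$ on the twists by $\lambda$ of Artin representations. These determine the element, and (2) follows.
\end{proof}

\subsection{Invariance under anticyclotomic twists}

\begin{proposition}\label{prop:twist}
Let $M/M_0$ be a quadratic extension of number fields and $\Psi:G_M\to\cO^\times$ a character with $\Psi\circ\Ver=\eta_{M/M_0}\chi$. Let $A$ be a finite abelian $2$-quotient of $G_M$ in which the image of $\Ver$ is trivial. For $(N_0,S)$ large, $f(\Ind\Psi\theta)=f(\Ind\Psi)$ for every $\cO$-algebra $R$ and every $\theta:A\to R^\times$.
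\end{proposition}

\begin{proof}
Let $B$ be the Galois group of the maximal abelian pro-$2$ extension of $M$ unramified outside $S$. The function $\xi\mapsto f(\Ind\Psi\xi)/f(\Ind\Psi)$ is a unit $U\in\widetilde\cO[[B]]$. The Tate dual of $\Ind\Psi\xi$ is $\Ind\Psi(\xi^t)^{-1}$, so Proposition \ref{prop:formula}(2) gives $U(\xi)U((\xi^t)^{-1})=1$. Let $b\in B\otimes\widetilde\cO$ be the class of $U-1$ modulo the square of the augmentation ideal. Then $tb=b$.

On characters of $A$ the function $U$ takes the values $\pm1$. The coefficients of its image in $\widetilde\cO[A]$ therefore lie in $\Z[\frac12,\mu_{2^\infty}]$ and are integral at $2$, so they are algebraic integers. In every complex embedding the squares of their absolute values sum to $1$. Hence only one of them is nonzero (this is Higman's argument), and the image of $U$ is an element $g\in A$.

Let $\theta:A\to\Q_2/\Z_2$ be a character. By Tate's theorem that $H^2(G_{M_0},\Q_2/\Z_2)=0$, we have $\theta=\xi-\xi^t$ for a character $\xi:G_M\to\Q_2/\Z_2$. For large $S$ all these $\xi$ factor through $B$. Extending linearly to $B\otimes\widetilde\cO$, we get $\theta(g)=\theta(b)=\xi(b)-\xi(tb)=0$. So $g=1$.
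\end{proof}

\section{Congruences}\label{sec:cong}

\begin{theorem}\label{thm:cong}
Let $V,V'$ be symplectic representations of $G_K$ with $\overline V\cong\overline{V'}$. Then $f(\Ind V)=f(\Ind V')$ for $(N_0,S)$ large. In particular $F(\Ind V)=F(\Ind V')$ whenever both are defined.
\end{theorem}

\subsection{Representations of pro-$2$ groups}

Let $M/M_0$ be an extension of number fields of degree at most $2$. Let $\zeta$ be a character of $G_M$ of odd order with $\zeta^t=\zeta^{-1}$. If $M=M_0$ we put $t=1$, so that $\zeta=1$. Let $\cG=G_M(2)$ be the maximal pro-$2$ quotient. For a representation $X$ of $\cG$ put
\[I(X)=\Ind(\zeta\lambda X),\qquad X^\sharp=\omega\,(X^\vee)^t .\]
Then $I(X)^*\cong I(X^\sharp)$. The corresponding involution $\sharp$ of $K(\cG)$ is that of Appendix \ref{app:K1}, with $\tau(g)=tg^{-1}t^{-1}$.

We say that $X$ is \emph{polarized} in the following two situations. If $M=M_0$, it is given by a homomorphism $\cG\to\GSp_{2n}(R)$ with multiplier $\omega$. If $M\ne M_0$, let $\cN_n\subset\GSp_{2n}$ be the normalizer of the Siegel Levi subgroup. We ask for a homomorphism $G_{M_0}(2)\to\cN_n(R)$ with multiplier $\omega$, such that $\cG$ is the preimage of the Levi subgroup and acts on the first Lagrangian as $X$. In both cases $X^\sharp\cong X$.

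\begin{proposition}\label{prop:pro2}
Let $X,X'$ be polarized representations of the same rank over $\cO/8$. Then $f(I(X))\equiv f(I(X'))\bmod4$ for $(N_0,S)$ large.
\end{proposition}

\begin{proof}
\emph{Step 1: determinants.} If $M=M_0$, then $\det X=\det X'=\omega^n$. Suppose $M\neq M_0$. The character $\eta_{M/M_0}\omega$ is trivial at the real places of $M_0$ that become complex in $M$. By class field theory it equals $\Psi_0\circ\Ver$ for a character $\Psi_0$ of finite $2$-power order. A character is polarized exactly when its composite with $\Ver$ is $\eta_{M/M_0}\omega$. By Proposition \ref{prop:twist} for $\Psi=\zeta\lambda\Psi_0$, the function $f\circ I$ takes the same value on any finite set of polarized characters, once $S$ is large.

We have $\det X\circ\Ver=(\eta_{M/M_0}\omega)^n$, so $\Psi_0^{n+1}/\det X$ is polarized. Add this character to $X$, do the same for $X'$, and add $\Psi_0$ to both if necessary. We may thus assume that $n$ is odd and $\det X=\det X'=\Psi_0^n$. Since $n$ is odd, we can rescale the pairings so that $X$ and $X'$ have the same image in $\cN_n/\SL_n$ as $\Psi_0^{\oplus n}$.

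\emph{Step 2: the places above $2$.} Write $u\circ I=\prod_{v\mid2}u_v$, over the places $v$ of $M_0$. We claim that there are $e_v\in K(\cG)$ such that
\begin{equation}\label{eq:ev}
u_vu_v^\sharp\in\cZ\cdot e_ve_v^\sharp\qquad\text{and}\qquad(u_v/e_v)(X)=(u_v/e_v)(X').
\end{equation}
Here $\cZ$ is the subgroup generated by scalars and group elements.

Suppose that $v$ splits as $\{w,tw\}$, and let $I_w$ be the summand of $I$ at $w$. Take $e_v=h\circ I_w$. By \eqref{eq:locdual}, $u_vu_v^\sharp=e_ve_v^\sharp$, and $u_v=e_v$ on polarized representations.

Suppose that there is a single place $w$ above $v$, and put $\cG_w=G_{M_w}(2)$. By \eqref{eq:locdual}, $u_vu_v^\sharp$ is a $\sharp$-invariant element of $K(\cG_w)$. By Lemma \ref{lem:real}, the only $\tau$-fixed conjugacy class of $\cG_w$ is trivial. Lemma \ref{lem:K1}(1) gives $e_v\in K(\cG_w)$ with the first property in \eqref{eq:ev}. Consequently $(u_v/e_v)^2$ is constant on local polarized representations of given rank and determinant.

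We now use the theorem of Pa\v sk\=unas and Quast \cite{PQ}. Let $\mathsf G$ be a possibly disconnected reductive group such that the derived group $\mathsf G'$ of its identity component is simply connected. Then the framed deformation rings of a $2$-adic Galois group in $\mathsf G$, with fixed image in $\mathsf G/\mathsf G'$, are $\cO$-flat domains, also after enlarging $\cO$. We apply this to $\GSp_{2n}$ and $\cN_n$. It shows that $u_v/e_v$ is constant on each such ring.

The constant does not depend on the residual representation. Indeed, take a point in characteristic zero. If $\cG_w$ acts nontrivially on its reduction, then the reduction either has a fixed isotropic vector or splits off a fixed non-isotropic line. In the first case, conjugate by the associated cocharacter, evaluated at a root of a uniformizer. By induction we reach a lattice whose reduction is trivial on $\cG_w$. For $\cN_n$ the remaining datum is a nondegenerate symmetric form of odd rank over $\overline\F_2$, which is unique up to isomorphism. This proves \eqref{eq:ev}.

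\emph{Step 3: the global element.} Let $\Delta$ be a finite $t$-stable quotient of $\cG$ through which $X$, $X'$ and $\omega$ factor. By Lemma \ref{lem:real} and compactness, there is a larger such quotient $\Delta'$ with the following property. Every $\tau$-fixed class of $\Delta'$ with $\omega=-1$ maps to the class of a complex conjugation in $\Delta$, and there is no such class if $M\ne M_0$. Take $S$ so large that $\Delta'$ is unramified outside $S$, and then choose the $e_v$. Put
\[x=(f'\circ I)\prod_ve_v\in K(\Delta').\]
By Proposition \ref{prop:formula}(2) and \eqref{eq:ev}, we have $xx^\sharp\in\cZ$, and it suffices to show that $x(X)\equiv x(X')\bmod4$.

Let $\nu_-$ be as in Appendix \ref{app:K1}. The measure $\nu_-(x)$ on $\Delta'$ is $\tau$-invariant. So its image on $\Delta$ has even coefficient at every $\tau$-fixed class, except possibly at classes of complex conjugations $c$ when $M=M_0$.

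For such a $c$, consider units $x_c=\alpha+\beta c$ with $\alpha+\beta=1$ and $\alpha-\beta\in1+2W$. They satisfy $x_cx_c^\sharp=\alpha^2-\beta^2\in\cZ$. The coefficient of $c$ in $\nu_-(x_c)$ is $-\frac12\log(\alpha-\beta)$, which can be any element of $W$. Dividing $x$ by suitable $x_c$ and applying Lemma \ref{lem:K1}(2), we get
\[x\in\cZ\cdot(y/y^\sharp)\cdot\prod x_c\qquad\text{in }K(\Delta).\]

The factor $y/y^\sharp$ has value $1$ on $X$ and $X'$. Elements of $\cZ$ have the same value on both, by Step 1. It remains to treat $x_c$. Let $P$ be the characteristic polynomial of $c$ on $X$, and put $P_0=(s^2-1)^n$. The adjoint of $c$ is $-c$, so $P$ is even and $P^2=P_0^2$ over $\cO/8$. The polynomial $P+P_0$ has leading coefficient $2$, so Gauss's lemma gives $P\equiv P_0\bmod4$. The same holds for $X'$. Hence $x_c(X)\equiv x_c(X')\bmod4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cong}}

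By Proposition \ref{prop:formula}(2), $f(\Ind V)/f(\Ind V')=\pm1$. So it suffices to prove a congruence modulo $4$. After enlarging $E$, choose self-dual lattices $T,T'$. Let $\Delta$ be a finite quotient of $G_K$ through which $\omega$, $\lambda^{-1}T/8$ and $\lambda^{-1}T'/8$ factor.

Solomon's induction theorem gives an odd integer $m$ and a relation of characters
\begin{equation}\label{eq:solomon}
m\cdot1=\sum n_H\Ind_H^\Delta1,\qquad H=Z\rtimes P,
\end{equation}
with $Z$ cyclic of odd order and $P$ a $2$-group. Tensor it with $V$ and with $V'$. By multiplicativity we may assume that $\Delta=Z\rtimes P$.

Decompose $\lambda^{-1}T/8$ into eigenspaces for $Z$, and group them under $P$ and duality. There are three kinds of summands.
\begin{itemize}
\item The $Z$-invariants are polarized, with $M=M_0=K$.
\item Let $\zeta\ne1$ be $P$-conjugate to $\zeta^{-1}$. Let $M$ and $M_0$ be the fixed fields of the stabilizers of $\zeta$ and of $\{\zeta^{\pm1}\}$. Extend $\zeta$ trivially to its stabilizer in $P$. The $\zeta$-eigenspace is $\zeta X$ with $X$ polarized, and the orbit contributes $I(X)$ to $\Ind T/8$.
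\item The remaining orbits contribute a sum $Y\oplus Y^*$.
\end{itemize}
The ranks of all the eigenspaces are determined by $\overline V$, so they are the same for $T'$. Apply Proposition \ref{prop:pro2} to the first two kinds, and Proposition \ref{prop:formula}(2) to the third. \qed

\section{Comparison with root numbers}\label{sec:dR}

Call a Weil--Deligne representation of $\Q_2$ \emph{good} if $N$ is an isomorphism between its generalized eigenspaces for the trivial character and for the character of $\Q_2(1)$. This property passes to duals, and to the third term of an exact sequence. A symplectic representation is good exactly when it does not contain the trivial representation.

Let $D$ be a de Rham $(\varphi,\Gamma)$-module with $\WD(D)$ good. Then $D$ is generic, the exponential identifies $D_{\mathrm{dR}}(D)/\mathrm{Fil}^0$ with $H^1_f(D)$, and $H^1_f(D^*)$ is the annihilator of $H^1_f(D)$ \cite[\S2]{Nak1}. For $D$ symplectic put
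\[r(D)=o(H^1_f(D))\,w_2(D)\,w_\infty(D).\]
Let $V$ be a symplectic geometric representation of $G_\Q$ satisfying (H). Since $\dim H^1_f(\Q,V)=a+\dim(L\cap H^1_f(\Q_2,V))$, formula \eqref{eq:lag} gives
\begin{equation}\label{eq:Fdr}
F(V)=\fd(V)\,r(V|_{G_{\Q_2}}).
\end{equation}

\begin{theorem}\label{thm:r}
We have $r(D)=1$ for every good symplectic de Rham module $D$.
\end{theorem}

Together with \eqref{eq:Fdr} and Theorem \ref{thm:cong}, this proves Theorem \ref{thm:B}. We need two lemmas.

\begin{lemma}\label{lem:WD}
The sign $r(D)$ depends only on the symplectic representation $\sigma=\WD(D)$. It equals $1$ if $\sigma$ has a good Lagrangian subrepresentation.
\end{lemma}

\begin{proof}
We use the equivalence between de Rham modules and filtered Weil--Deligne representations \cite{Berger,BS}. A good Lagrangian in $\sigma$ gives a saturated Lagrangian $U\subset D$. Let $h_1,\dots,h_n$ be its Hodge--Tate weights. The space $H^1_f(D)\cap H^1(U)=H^1_f(U)$ has dimension $\#\{i:h_i\ge1\}$. By \eqref{eq:lag} and \eqref{eq:met},
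\[o(H^1_f(D))=\det\WD(U)(-1)\cdot(-1)^{\sum h_i+\#\{i:h_i\le0\}}.\]
The last factor is $w_\infty(D)$, because $D$ has weights $h_i$ and $1-h_i$.

The root number of $\sigma^{\mathrm{ss}}$ is $\det\WD(U)(-1)$. The correction for monodromy is the determinant of $-\mathrm{Fr}$ on the self-dual space $\sigma^{I_2}/\ker N$. It equals $(-1)^j$, where $j$ is the multiplicity of the trivial character in $\sigma^{\mathrm{ss}}$. This multiplicity is even because $\WD(U)$ is good. So $r(D)=1$.

If $D$ and $D'$ have the same $\sigma$, negate the form on $D'$. The diagonal is then a good Lagrangian in $\WD(D\oplus D')$, so $r(D)r(D')=1$.
\end{proof}

Every symplectic $\sigma$ comes from some $D$, by choosing a Lagrangian filtration. So we may write $r(\sigma)$.

\begin{lemma}\label{lem:GZK}
Let $M_0$ be totally real and $V$ the symplectic representation of a Hilbert newform of parallel weight $2$ and trivial character. Assume that $[M_0:\Q]$ is odd or that some prime divides the level exactly once. Then $\fd(V\otimes\eta)=1$ for some quadratic character $\eta$ that is trivial at the places above $2$.
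\end{lemma}

\begin{proof}
Consider characters $\eta$ that are locally trivial above $2$ and at the primes of the level. Such a twist multiplies the root number by the product of the signs of $\eta$ at the real places, so some twist has root number $1$. By \cite[Theorem B]{FH}, some such twist has nonzero central value. The associated abelian variety then has finite Mordell--Weil and Tate--Shafarevich groups, by \cite[Theorem A]{Zhang}; see also \cite{NekES}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:r}]
Take an irreducible subrepresentation of $\ker N\subset\sigma$. If it is the character of $\Q_2(1)$, add its preimage under $N$ in the generalized eigenspace of the trivial character. We obtain a good subrepresentation $\rho$ which is either irreducible or the representation $\mathrm{St}$ of a Tate curve. It is isotropic or nondegenerate.

If $\rho$ is isotropic, then $\rho^\perp$ is a good Lagrangian in $\sigma\oplus\rho^\perp/\rho$, with the second form negated. So $r(\sigma)=r(\rho^\perp/\rho)$. Otherwise $r(\sigma)=r(\rho)r(\rho^\perp)$. By induction we may assume that $\sigma$ is $\mathrm{St}$ or irreducible.

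For $\mathrm{St}$, take an elliptic curve over $\Q$ with a rational point of order $2$ and split multiplicative reduction at $2$. Its Tate module has the same semisimplified reduction as $\lambda\oplus\lambda^*$, so $F=1$ by Theorem \ref{thm:cong}. Also $\fd=1$ by \cite{Monsky}. So $r(\mathrm{St})=1$ by \eqref{eq:Fdr}.

An irreducible symplectic $\sigma$ is the twist by $|\cdot|^{1/2}$ of a symplectic Artin representation. By the symplectic induction theorem \cite[III.5]{Martinet}, such an Artin representation is an integral combination of representations $\rho\oplus\rho^\vee$ and $\Ind_{L'}^{\Q_2}\vartheta$. Here $L'/L$ is a quadratic extension of $2$-adic fields and $\vartheta$ is a finite order character with $\vartheta|_{L^\times}=\eta_{L'/L}$. The first kind has $r=1$ by Lemma \ref{lem:WD}. Write $r(\vartheta)$ for the value of $r$ on the second kind.

Choose a totally real field $M_0$ of odd degree with a place $v$ such that $M_{0,v}=L$. Choose a quadratic CM extension $M$ with $M_v=L'$, split at the other places above $2$. For each CM type there is a Hecke character of $M$ of that type and of weight $-1$, whose $2$-adic character $\Psi$ satisfies $\Psi\circ\Ver=\eta_{M/M_0}\chi$, and whose Weil representation at $v$ is $\vartheta|\cdot|^{1/2}$. Indeed, one extends a character from the compact subgroup $L'^\times/L^\times\times\prod_{\infty}\mathbf C^\times/\mathbf R^\times$ of $\mathbf A_M^\times/M^\times\mathbf A_{M_0}^\times$.

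The split places contribute $1$ to $r$. Lemma \ref{lem:GZK}, formula \eqref{eq:Fdr} and Theorem \ref{thm:cong} now give
\begin{equation}\label{eq:rCM}
r(\vartheta)=F(\Ind\Psi),\qquad\text{which depends only on }\overline\Psi .
\end{equation}
Identify $\overline\Psi$ with its Teichm\"uller lift, which is trivial on the image of $\Ver$. Suppose that $\overline\Psi$ is trivial at $v$. Replacing $\Psi$ by $\Psi/\overline\Psi$ does not change $\vartheta$, and makes the reduction trivial. So $r(\vartheta)=1$ in this case. It always occurs when $L'/L$ is ramified, because $L'^\times/L^\times$ is then a pro-$2$ group.

Let $L'/L$ be unramified, with residue fields $k'/k$. Let $\Psi_1$ have the same $\vartheta$ as $\Psi$, and a CM type differing at one embedding above $v$. At $v$, the ratio $\overline\Psi/\overline\Psi_1$ is a generator $\mu$ of the character group of $k'^\times/k^\times$. The character $\Psi_1\overline\Psi/\overline\Psi_1$ has the same reduction as $\Psi$, so \eqref{eq:rCM} gives $r(\vartheta\mu)=r(\vartheta)$. Multiplying $\vartheta$ by a suitable power of $\mu$, we reach the case already treated.
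\end{proof}

\section{Application to the parity conjecture}\label{sec:app}

\begin{lemma}\label{lem:lift}
Let $M/M_0$ be a quadratic extension of totally real fields, and $\zeta\ne1$ a character of $G_M$ of odd order with $\zeta^t=\zeta^{-1}$. Then $\overline\rho=\Ind_M^{M_0}\overline\zeta$ is the reduction of a representation as in Lemma \ref{lem:GZK}.
\end{lemma}

\begin{proof}
Twist $\zeta$ by a quadratic character with opposite signs at the two places above each real place of $M_0$. The induced representation is totally odd, so it comes from a Hilbert cusp form of weight one. Multiplying by a power of the Hasse invariant gives a congruent cusp form of cohomological weight; see \cite[\S5.1]{Allen}.

Let $B$ be the quaternion algebra over $M_0$ that is unramified at all finite places and split at no more than one real place. Let $\mathfrak m$ be the Hecke ideal of $\overline\rho$. It is not Eisenstein, since $\overline\rho$ is irreducible. Take a level $U$ so small that the coefficient system is residually trivial and that arithmetic subgroups are torsion-free modulo the centre. Then $H^i(X_U,\overline\F_2)_{\mathfrak m}\ne0$, where $X_U$ is the associated finite set ($i=0$) or Shimura curve ($i=1$).

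The finite central group acts on this space through a $2$-group, because $\det\overline\rho=1$. So it has nonzero invariants. For curves, $H^0$ is Eisenstein, so by Hochschild--Serre the invariants come from the quotient of $X_U$ by the centre. The integral cohomology of this quotient is torsion-free. We obtain a newform of weight $2$ and trivial character that lifts $\overline\rho$.

If $[M_0:\Q]$ is even, then $B$ is definite and we raise the level by Ribet's argument. Take a good prime $\mathfrak q$ with $\overline\rho(\mathrm{Fr}_{\mathfrak q})=1$. At $\mathfrak m$, the map from two copies of the forms of level $U$ to the forms of level $U_0(\mathfrak q)$ is residually injective, since its kernel is Eisenstein. Its composite with its adjoint has entries $T_{\mathfrak q}$ and $N\mathfrak q+1$, which lie in $\mathfrak m$. So the map is not an isomorphism, and there is a congruent form whose level is exactly divisible by $\mathfrak q$.
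\end{proof}

\begin{theorem}\label{thm:general}
Let $V$ be a symplectic geometric $2$-adic representation of $G_K$ satisfying \textup{(H)}. Then $\fd(V)=1$ in each of the following cases:
\begin{enumerate}
\item $K$ is totally real and all complex conjugations act trivially on $\overline V$;
\item every nontrivial self-dual simple constituent of $\overline V$ has even multiplicity.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:r} and \eqref{eq:Fdr}, $\fd(V)=F(\Ind V)$. Call a virtual mod $2$ representation of $G_K$ \emph{known} if it is an integral combination of reductions of symplectic representations $V_i$ with $F(\Ind V_i)=1$. By Theorem \ref{thm:cong} and multiplicativity, $\fd(V)=1$ as soon as an odd multiple of $\overline V$ is known. Induction from a finite extension preserves this property.

Every class $\overline Y+\overline Y^\vee$ is known. Indeed $\overline Y$ is an integral combination of reductions of Artin representations $Y_i$, and Proposition \ref{prop:formula}(1) applies to $\lambda Y_i\oplus(\lambda Y_i)^*$. In case (2), $\overline V$ is self-dual of even dimension, so the trivial constituent also has even multiplicity. Thus $\overline V=\overline Y+\overline Y^\vee$.

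In case (1), apply \eqref{eq:solomon} to the image of $\overline V$. We may assume that this image is $Z\rtimes P$, and all the fields involved remain totally real. The simple modules of $Z\rtimes P$ in characteristic $2$ are induced from the characters $\zeta$ of $Z$, extended trivially to their stabilizers. The nontrivial self-dual ones are therefore $\Ind_{M_0}^K\overline\rho$, with $\overline\rho$ as in Lemma \ref{lem:lift}. They are known by Lemmas \ref{lem:lift} and \ref{lem:GZK}. They have even dimension, so the rest of $\overline V$ has the form $\overline Y+\overline Y^\vee$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A normal $2$-subgroup acts trivially on every simple module in characteristic $2$. In case (1), complex conjugation is central, so Theorem \ref{thm:general}(1) applies. In case (2), $\overline V$ factors through a group of odd order. Such a group has no nontrivial self-dual simple module, so Theorem \ref{thm:general}(2) applies.
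\end{proof}

\appendix

\section{Generic fibres}

\begin{lemma}\label{lem:units}
Let $R$ be a Cohen--Macaulay flat $W(k)$-algebra such that $R/2$ is a domain. Every unit $e$ on the rigid generic fibre of $R$ lies in $2^{\Z}R^\times$.
\end{lemma}

\begin{proof}
By the Cohen--Gabber theorem, $R$ is finite over some $R_0=W(k)[[x_1,\dots,x_d]]$ and generically \'etale over it modulo $2$. It is free over $R_0$. Write $e=\sum e_jb_j$ in a basis, with $e_j$ analytic on the open polydisc.

Let $k'$ be an algebraically closed field containing elements $y_1,\dots,y_d$ that are algebraically independent over $k$. Substitute $x_i=[y_i]x$. This substitution is injective modulo $2$, and it preserves the Gauss norms of each radius. So $R$ becomes finite \'etale over the integral bounded Robba ring of $W(k')$.

That ring is henselian with residue field $k'((x))$. Its finite \'etale algebras are products of rings of the same kind, compatibly with passage to the full Robba rings \cite{Kedlaya}. Units of a Robba ring are bounded. Hence the $e_j$ are bounded and $e\in R[1/2]$. The same holds for $e^{-1}$, and $2$ is prime in $R$.
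\end{proof}

\section{$K_1$ of group rings}\label{app:K1}

Let $\cG$ be a finitely generated pro-$2$ group with a character $\omega:\cG\to\{\pm1\}$. Let $\tau$ be an anti-automorphism that preserves $\omega$ and whose square is inner. The map $g\mapsto\omega(g)\tau(g)$ induces an involution $\sharp$ of $K(\cG)$. Let $\cZ$ be the subgroup generated by $W^\times$ and $\cG$.

The Oliver--Taylor logarithm is
\[\nu(x)=\log x-\tfrac12\Phi(\log x),\qquad\Phi\Big(\sum a_g[g]\Big)=\sum\mathrm{Frob}(a_g)[g^2].\]
It is a surjection from $K(\cG)$ onto the $W$-valued measures on the space of conjugacy classes, and $\cZ=\nu^{-1}(W[1])$. See \cite[Theorem 6.6]{Oliver} and \cite{IV}; the cokernel that occurs for finite residue fields disappears over $W$.

Let $\nu_-(x)$ be the restriction of $\nu(x)$ to the classes with $\omega=-1$. Squares lie in $\ker\omega$, so this is also the restriction of $\log x$. Since $\log x^\sharp=\omega\cdot\tau\log x$, we obtain
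\begin{equation}\label{eq:nu}
\nu_-(x^\sharp)=-\tau\nu_-(x),\qquad\text{and}\qquad\nu(x^\sharp)=\tau\nu(x)\ \text{ if }\nu_-(x)=0 .
\end{equation}

\begin{lemma}\label{lem:K1}
\begin{enumerate}
\item If the trivial class is the only $\tau$-fixed class and $x=x^\sharp$, then $x\in\cZ\cdot yy^\sharp$ for some $y$.
\item Let $\cG$ be finite and $xx^\sharp\in\cZ$. If $\nu_-(x)$ has coefficients in $2W$ at the $\tau$-fixed classes, then $x\in\cZ\cdot y/y^\sharp$ for some $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The measure $\nu_-(x)$ is anti-invariant, and $\tau$ acts freely on the classes with $\omega=-1$. So $\nu_-(x)=\beta-\tau\beta$. Choose $y$ with $\nu(y)=\beta$ and divide $x$ by $yy^\sharp$. We may then assume that $\nu_-(x)=0$, so that $\nu(x)$ is invariant.

Partition the nontrivial classes in $\ker\omega$ into open and closed sets $Y_j\sqcup\tau Y_j$ shrinking to $[1]$. The sum
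\[\beta'=\sum_j\big(\nu(x)|_{Y_j}-\nu(x)(Y_j)[1]\big)\]
is a measure on $\ker\omega$, and $\nu(x)-\beta'-\tau\beta'\in W[1]$. Choose $y'$ with $\nu(y')=\beta'$. By \eqref{eq:nu}, $x/(y'y'^\sharp)\in\cZ$.

(2) Now $\nu_-(x)$ is invariant and even at the fixed classes, so it equals $\beta+\tau\beta$. Choose $y$ with $\nu(y)=\beta$ and divide $x$ by $y/y^\sharp$. We may then assume that $\nu_-(x)=0$, so that $\nu(x)+\tau\nu(x)\in W[1]$. Hence $\nu(x)\in\beta'-\tau\beta'+W[1]$ with $\beta'$ supported on $\ker\omega$, and we conclude as before.
\end{proof}

\begin{lemma}\label{lem:real}
Let $M_0$ be a number field or a finite extension of $\Q_2$. Suppose that $sgs^{-1}=g^{-1}$ in $G_{M_0}(2)$, with $g\neq1$. Then $M_0$ is a number field, and either $\omega(g)=1$, or $g$ is a complex conjugation and $s\in\langle g\rangle$.
\end{lemma}

\begin{proof}
By Becker's form of the Artin--Schreier theorem \cite{Becker}, the nontrivial elements of finite order are complex conjugations, and each generates its own centralizer. This settles the case where $g$ has finite order. If $g$ has infinite order and $s$ has finite order, then $s$ and $sg$ are complex conjugations, so $\omega(g)=1$.

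If both have infinite order, then $g$ and $s^2$ generate a closed subgroup isomorphic to $\Z_2^2$, which has $H^2(\Z_2^2,\Q_2/\Z_2)\ne0$. By Tate's theorem this cohomology group vanishes for every open subgroup of $G_{M_0}(2)$, hence for every closed subgroup. This is a contradiction.
\end{proof}

\end{document}
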